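\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\Comp}{\operatorname{Comp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ball}{\mathfrak{B}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Free}{\mathsf{Free}}
\newcommand{\Fin}{\mathsf{Fin}}
\newcommand{\ls}{\lesssim}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{mainteo}{Main Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{example}[lemma]{Example}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Isolated composition operators on the Hardy space}
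\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47B33. Secondary 30H10, 60G46.}

\begin{abstract}
We give a necessary and sufficient condition, valid for every analytic
self-map of the disc, for a composition operator on $H^2$ to be isolated
in the operator norm. This answers a question of Shapiro and Sundberg
from 1990. The condition involves only the boundary values of the
symbol, and is a perturbation of the Szeg\H{o} condition that describes
extreme points. It also yields a function-theoretic description of the
component of the compact composition operators. The proof uses
holomorphic martingales and a fixed point argument.
\end{abstract}

\maketitle

\section{Introduction}

Write $\D$ for the open unit disc, $\T$ for its boundary, $m$ for
normalized Lebesgue measure on $\T$, and $\ball$ for the closed unit
ball of $H^\infty$. Each analytic map $\varphi\colon\D\to\D$ induces a
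bounded operator $C_\varphi f=f\circ\varphi$ on the Hardy space $H^2$;
see \cite{CMc} for the general theory. We give the set $\Comp(H^2)$ of
these operators the norm topology.

Berkson \cite{Be} discovered that $C_\varphi$ is an isolated point of
$\Comp(H^2)$ if $|\varphi|=1$ on a set of positive measure. Shapiro and
Sundberg \cite{ShSu} proved that $C_\varphi$ can be isolated only if
$\varphi$ is an extreme point of $\ball$, that is, only if
$\log(1-|\varphi|)$ is not integrable. They also found that sufficiently
regular univalent extreme points give isolated operators, whereas some
other extreme points give compact, hence non-isolated, ones. Their work
left the following question.
\begin{itemize}
\item[(A)] \emph{For which $\varphi$ is $C_\varphi$ isolated in
$\Comp(H^2)$?}
\end{itemize}

The compact composition operators all lie in one component
$\Comp_K(H^2)$. MacCluer \cite{Mc} showed that the symbols of its
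members have no finite angular derivative. Gallardo-Guti\'errez,
Gonz\'alez, Nieminen and Saksman \cite{GGNS} constructed non-compact
members, as well as an isolated operator whose symbol has no finite
angular derivative, and they asked:
\begin{itemize}
\item[(B)] \emph{Which composition operators belong to $\Comp_K(H^2)$?}
\end{itemize}

A further problem from \cite{ShSu}, that of describing the compact
differences $C_\varphi-C_\psi$, has been solved by Choe, Choi, Koo and
Yang \cite{CCKY}; see also \cite{CCKP} and the essential norm estimates
of Li and Shi \cite{LiSh}. These results compare two given operators
through the joint distribution of their symbols. They do not decide
whether a given $\varphi$ has any neighbour, and we know of no published
answer to (A) for general symbols.

Our answer needs two definitions. For an arc $I\subset\T$ put $|I|=m(I)$
and $S(I)=\{r\zeta:\zeta\in I,\ 1-|I|\le r\le1\}$. A measurable function
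$b\ge0$ on $\T$ is \emph{$\eps$-negligible} for $\varphi$ if
\begin{equation}\label{eq:negl}
 m\{\zeta:\varphi(\zeta)\in S(I),\ b(\zeta)>|I|\}\le\eps|I|
 \qquad\text{for all arcs }I.
\end{equation}
For $h\in H^1$ let $\theta_h=|\arg(h\varphi)|\in[0,\pi]$ on $\T$, with
$\theta_h=0$ where $h\varphi=0$, and put
\[
 \Lambda_\varphi(b)=\sup_{|c|=1}\ \inf_{h\in H^1,\ h(0)=c}\
 \int_\T|h|\bigl(1-|\varphi|+\theta_h\min(\theta_h,b)\bigr)\,dm .
\]

\begin{mainteo}
For any analytic map $\varphi\colon\D\to\D$ the following are
equivalent.
\begin{enumerate}
\item[(i)] $C_\varphi$ is not isolated in $\Comp(H^2)$.
\item[(ii)] For every $\eps>0$ there is an $\eps$-negligible $b$ with
$\Lambda_\varphi(b)>0$.
\item[(iii)] For every $\eps>0$ there is $\psi\in\ball$,
$\psi\ne\varphi$, such that $|\psi-\varphi|$ is $\eps$-negligible for
$\varphi$.
\end{enumerate}
\end{mainteo}

By Szeg\H{o}'s theorem,
$\Lambda_\varphi(0)=\exp\int\log(1-|\varphi|)\,dm$. Moreover, $b$ is
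$0$-negligible exactly when $b\le1-|\varphi|$ a.e. Thus with $\eps=0$
conditions (ii) and (iii) say that $\varphi$ is not extreme. The theorem
identifies the amount by which the condition of Shapiro and Sundberg
must be relaxed in order to become necessary and sufficient.

The difficult implication is (iii)$\Rightarrow$(i). For $C_\psi$ to be
near $C_\varphi$, the difference $|\psi-\varphi|$ must be negligible
both for $\varphi$ and for $\psi$. The first requirement is a fixed
bound on the size of $\psi-\varphi$. The second concerns the value
distribution of the unknown function $\psi$. We show that it can always
be arranged by bending $\psi-\varphi$ with a bounded analytic factor.

Call $C_\varphi$ \emph{essentially isolated} if the essential norms
$\|C_\varphi-C_\psi\|_e$, $\psi\ne\varphi$, are bounded away from zero.
The proof gives two further results, the second of which answers (B).

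\begin{corollary}\label{cor:ess}
Every isolated composition operator on $H^2$ is essentially isolated.
The non-isolated ones form the closure of the set of those with
non-extreme symbol.
\end{corollary}

\begin{corollary}\label{cor:comp}
$C_\varphi\in\Comp_K(H^2)$ if and only if $\varphi$ has no finite
angular derivative and satisfies condition \textup{(ii)}.
\end{corollary}

Section~\ref{sec:pre} contains the tools we use, and
Section~\ref{sec:dist} estimates the distance between two composition
operators. Main Theorem is proved in Section~\ref{sec:main}; the idea is
explained in Remark~\ref{re:heur}. Section~\ref{sec:comp} deals with
Corollary~\ref{cor:comp}. Section~\ref{sec:further} gives explicit tests
and open problems.

\section{Carleson windows and holomorphic martingales}\label{sec:pre}

\subsection{Notation}
Put $\Delta(a)=1-|a|^2$. An arc $I$ has midpoint $\zeta_I$, and
$w_I=(1-|I|)\zeta_I$. For $w\in\D$ and $a\in\overline\D$ let
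\[
 F_w(a)=\frac{1+\bar wa}{1-\bar wa},\qquad
 P_w(a)=\re F_w(a)=\frac{\Delta(w)+|w|^2\Delta(a)}{|1-\bar wa|^2}.
\]
Then $\Delta(a)|1-\bar wa|^{-2}\le P_w(a)\le2|1-\bar wa|^{-1}$, and
$P_{w_I}\gtrsim1/|I|$ on $S(I)$. For $\zeta\in\T$ the map
$\Phi_\zeta(a)=i(\zeta-a)/(\zeta+a)$ takes $\D$ onto the upper
half-plane, and
\[
 \im\Phi_\zeta(a)=\frac{\Delta(a)}{|\zeta+a|^2},\qquad
 |\Phi_\zeta(a)-\overline{\Phi_\zeta(w)}|
 =\frac{2|1-\bar wa|}{|\zeta+a|\,|\zeta+w|}.
\]

\subsection{Brownian motion}
Let $B$ be planar Brownian motion started at $0$ and stopped on $\T$.
We denote its exit time by $\infty$, so that $\sigma<\infty$ means
``strictly before $B$ reaches $\T$''. We write $f_\sigma=f(B_\sigma)$,
and $\E_\sigma$, $\Prob_\sigma$ for conditioning at a stopping time
$\sigma$. If $f\in\ball$, then $P_w(f)$ is harmonic, so
\begin{equation}\label{eq:carl}
 \Prob_\sigma(f_\infty\in S(I))\ls|I|\,P_{w_I}(f_\sigma)
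 \ls|I|/\Delta(f_\sigma).
\end{equation}
If $u$ is analytic with $\im u\ge0$, then by conformal invariance
\begin{equation}\label{eq:weak}
 \Prob_\sigma\Bigl(\sup_{t\ge\sigma}|u_t-u_\sigma|\ge a\Bigr)
 \ls\im u_\sigma/a .
\end{equation}

A \emph{holomorphic martingale} is a constant plus a stochastic integral
$\int H\,dB$ with complex $H$. The method of constructing analytic
functions from such martingales is due to Varopoulos \cite{Va}; see
\cite[Ch.~1]{Mu}. We need three standard facts.
\begin{itemize}
\item Analytic functions of $B$, and products of holomorphic
martingales, are holomorphic martingales, subject to integrability.
\item If $\sigma\le\tau$ and $k$ is a bounded real random variable,
determined at time $\tau$, with $\E_\sigma k=0$, then there is a square
integrable holomorphic martingale $W$ which vanishes up to time
$\sigma$, is constant after $\tau$, and has $\im W_\infty=k$.
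\item If $W$ is a square integrable holomorphic martingale and $W_0=0$,
then $\E[W_\infty\mid B_\infty]$ is an $H^2$ function vanishing at $0$.
\end{itemize}

\begin{lemma}\label{le:L2}
Let $f,u\in H^\infty$ with $\inf\im u>0$. If $\sigma\le\tau$ and
$|\im f_\tau|\le\kappa\im u_\tau$, then
\[
 \E_\sigma\bigl[|f_\tau-f_\sigma|^2\im(-1/u_\tau)\bigr]
 \le4\kappa^2\im u_\sigma .
\]
\end{lemma}

\begin{proof}
For $g=f_\tau-f_\sigma$ and $q=g/u_\tau$ we have
$|q|^2\im u_\tau=2\re q\,\im g-\im(qg)$. Since
$\E_\sigma q=\E_\sigma[qg]=0$, it follows that
\[
 \E_\sigma[|q|^2\im u_\tau]=2\E_\sigma[\re q\,\im f_\tau]
 \le2\kappa\,\E_\sigma[|q|\im u_\tau].
\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A weak type estimate}
The kernel $|1-\bar wa|^{-2}$ is bounded on $L^2(\D)$ by Schur's test,
and satisfies the Calder\'on--Zygmund estimates in the plane. It is
therefore of weak type $(1,1)$. Since it is essentially constant in $w$
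on Whitney squares, every finite positive measure $\mu$ on
$\overline\D$ satisfies
\begin{equation}\label{eq:w11}
 \sum\Bigl\{|I|^2: I\text{ dyadic},\
 \int\frac{d\mu(a)}{|1-\bar w_Ia|^2}\ge t\Bigr\}\ls\frac{\|\mu\|}{t}.
\end{equation}

\section{The distance between two composition operators}\label{sec:dist}

Put
\[
 \mm(\varphi,\psi)=\sup_I\frac1{|I|}\int_{\{\varphi\in S(I)\}}
 \min\Bigl(1,\frac{|\varphi-\psi|}{|I|}\Bigr)^2dm .
\]
The next result is an operator norm version of the compactness criterion
of Choe, Choi, Koo and Park \cite{CCKP}. We include a proof because we
need uniform constants.

\begin{proposition}\label{pr:dist}
If $|\varphi(0)|,|\psi(0)|\le r_0<1$, then
\[
 \mm(\varphi,\psi)^{1/2}\ls\|C_\varphi-C_\psi\|\ls
 \bigl(\mm(\varphi,\psi)+\mm(\psi,\varphi)\bigr)^{1/4}.
\]
The first constant is absolute and the second depends on $r_0$. The
first estimate holds for the essential norm if the supremum is replaced
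by $\limsup_{|I|\to0}$.
\end{proposition}

\begin{proof}
Let $A=C_\varphi-C_\psi$ and $g=\varphi-\psi$. If $|I|\le1/2$ and $f$ is
the normalized reproducing kernel at $w_I$, then
$|Af|\gtrsim|I|^{-1/2}|g|/(|I|+|g|)$ on $\{\varphi\in S(I)\}$. These
kernels tend weakly to zero as $|I|\to0$. For long arcs use $f(z)=z$.
This proves the lower estimates.

Let $\mm=\mm(\varphi,\psi)+\mm(\psi,\varphi)$. Write
$f=f(0)+\sum_{n\ge0}f_n$, where $f_n$ has frequencies in
$[2^n,2^{n+1})$. With $\delta=2^{-n}$, Cauchy's estimates give
\[
 |f_n(a)-f_n(a')|^2\ls\min(1,|a-a'|/\delta)^2\,(u(a)+u(a')),
\]
where $u(a)=\delta^{-2}\int_{|v-a|<2\delta}|f_n(v)|^2dA(v)$. Let
$|v|\le1+2\delta$ and $j=1+(1-|v|)_+/\delta$. The points of
$\overline\D$ within $2\delta$ of $v$ lie in a window of size
$O(j\delta)$, so
\[
 \int_{\{|\varphi-v|<2\delta\}}\min(1,|g|/\delta)^2\,dm\ls j^3\delta\,\mm ,
\]
and the same holds for $\psi$. The mean of $|f_n|^2$ on the circle of
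radius $|v|$ is $O(e^{-2j}\|f_n\|^2)$. Fubini's theorem now gives
$\|Af_n\|^2\ls\mm\|f_n\|^2$.

Define the integer $n_\varphi(z)$ by
$2^{-n_\varphi-1}<1-|\varphi(z)|\le2^{-n_\varphi}$. The change of
variables formula and Littlewood's inequality for the counting function
yield
\[
 \int_{\{n_\varphi=j\}}|(f_n\circ\varphi)'|^2\log\frac1{|z|}\,dA
 \ls4^{-|n-j|}\|f_n\|^2 .
\]
So $t_\varphi=\sum_{|n-n_\varphi|>N}|(f_n\circ\varphi)'|$ has norm
$O(2^{-N}\|f\|)$ in $L^2(\log\frac1{|z|}dA)$. At each point at most
$4N+2$ indices are within $N$ of $n_\varphi$ or $n_\psi$, whence
\[
 |(Af)'|\le(4N+2)^{1/2}\Bigl(\sum_n|(Af_n)'|^2\Bigr)^{1/2}
 +t_\varphi+t_\psi .
\]
Also $|Af(0)|\ls|g(0)|\,\|f\|\ls\mm^{1/2}\|f\|$. The Littlewood--Paley
identity gives $\|A\|\ls(N\mm)^{1/2}+2^{-N}$, and we take
$N\approx\log(2+1/\mm)$.
\end{proof}

\section{Proof of Main Theorem: bending a one-sided
perturbation}\label{sec:main}

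We start with the equivalence of (ii) and (iii), which is a duality
argument.

\begin{lemma}\label{le:dual}
$\Lambda_\varphi(b)$ is comparable to the supremum of
$|\psi(0)-\varphi(0)|$ over all $\psi\in\ball$ with
$|\psi-\varphi|\le\max(b,1-|\varphi|)$ a.e.
\end{lemma}

\begin{proof}
We may assume $b\ge1-|\varphi|$, as this changes the integrand by a
bounded factor. At a point of $\T$ let
$Q=\{u-\varphi:|u|\le1,\ |u-\varphi|\le b\}$ and
$s(h)=\max_{g\in Q}\re hg$. We claim that
\[
 s(h)\asymp|h|\bigl(1-|\varphi|+\theta_h\min(\theta_h,b)\bigr).
\]
The upper bound holds because $s(h)/|h|$ is at most
$1-|\varphi|\cos\theta_h$ and at most $1-|\varphi|+\theta_hb$. For the
lower bound, $Q$ contains the disc of radius $1-|\varphi|$ about $0$,
which suffices if $|\varphi|\le1/2$. Otherwise we also test with a
rotation $u$ of $\varphi$ by the angle $\min(\theta_h,b)$ if
$\theta_h\le3\pi/4$, and with $u=(1-\min(b,1))\varphi$ if
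$\theta_h>3\pi/4$.

The functions $g\in L^\infty$ with $g\in Q$ a.e.\ form a weak* compact
convex set. By the minimax theorem,
\[
 \inf_{h(0)=c}\int s(h)\,dm=\sup_g\inf_{h(0)=c}\re\int hg\,dm .
\]
The last infimum is $\re c\,g(0)$ if $g\in H^\infty$, and $-\infty$
otherwise.
\end{proof}

If $b$ is $\eps$-negligible, so is $\max(b,1-|\varphi|)$. Hence (ii)
implies (iii). Conversely, let $\psi$ be as in (iii), and let
$\psi-\varphi$ vanish to order $n\ge0$ at $0$. Multiplying it by the
$n$th power of $-(1-z)^2/(4z)$, whose values on $\T$ lie in $[0,1]$, we
may assume $\psi(0)\ne\varphi(0)$. Then (ii) holds with
$b=|\psi-\varphi|$. Proposition~\ref{pr:dist} shows that (i) implies
(iii). The remaining implication is contained in the following theorem.

\begin{theorem}\label{th:bend}
Given $\varphi$ and $\delta>0$, there is $\eps>0$ with the following
property. If $\psi\in\ball$ and $|\psi-\varphi|$ is $\eps$-negligible
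for $\varphi$, then there is $\Omega\in H^\infty$ with
$|\Omega-1|\le1/2$ such that $\chi=\varphi+\eps\Omega(\psi-\varphi)$
satisfies
\[
 2\chi-\varphi\in\ball,\qquad\|C_\chi-C_\varphi\|\le\delta .
\]
\end{theorem}

\begin{remark}\label{re:heur}
Here is the idea, which plays no formal role. Where the perturbation is
large compared with $1-|\varphi|$, it is typically almost tangent to
$\T$, and it slides pieces of the image sideways. Each piece has small
mass, but many pieces, displaced by very different amounts, might end up
over the same window. This can happen only if most of them originally
had a gap over that window, that is, a place where $\varphi$ stays well
inside the disc. We turn the perturbation slightly inwards wherever a
piece slides over its own gap. The room available in the gap lets us
compensate for the turn, so that its conjugate function has no
long-range effect. The places that need turning depend on the final map,
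which is why a fixed point is required.
\end{remark}

We choose a large $\lambda$ and put $L=\lambda^4$. Then we choose, in
this order, a small $\eta>0$, a large integer $K$, and a small $\eps>0$.
Constants in $\ls$ depend only on $|\varphi(0)|$. Constants in $\ls_*$,
and those written $C_*$, may also depend on $\lambda$.

\subsection{A family of perturbations}
Fix $r<1$ and put
\[
 X(z)=\varphi(rz),\quad G(z)=\eps(\psi-\varphi)(rz),\quad
 Z=X+G,\quad\nu=\im(G\bar X).
\]
No estimate below depends on $r$. We first restate the hypothesis.

\begin{lemma}
For all stopping times $\sigma$, arcs $I$ and points $w\in\D$,
\begin{gather}
 \Prob\bigl(X_\sigma\in S(I),\ |G_\sigma|>C\eps|I|\bigr)\ls\eps|I|,
 \label{eq:H}\\
 \int_{\{|G|>L^{-2}|1-\bar wX|\}}
 \frac{\Delta(w)}{|1-\bar wX|^2}\,dm\ls\eps,\label{eq:H2}
\end{gather}
where $C$ is absolute.
\end{lemma}

\begin{proof}
Suppose that $\varphi(z)\in S(I)$ and $|\psi(z)-\varphi(z)|>C|I|$. By
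\eqref{eq:weak}, applied to $i(1-\bar\zeta_I\varphi)$, there is a fixed
dilate $I^*$ of $I$ such that $\{\varphi\in S(I^*)\}$ has harmonic
measure at least $3/4$ at $z$. By \eqref{eq:carl}, the set
$\{\psi\in S(3I^*)\}$ has harmonic measure at most $1/4$ if $C$ is
large. So $\{\varphi\in S(I^*),\ |\psi-\varphi|>|I^*|\}$ has harmonic
measure at least $1/2$. The strong Markov property and \eqref{eq:negl}
give \eqref{eq:H}. For \eqref{eq:H2}, apply \eqref{eq:H} on each of the
sets where $|1-\bar wX|\approx2^j\Delta(w)$, and sum.
\end{proof}

For real $s$ and $q$ we have the identities
\begin{gather}
 \Delta(X+sG)=(1-s\eps)\Delta(X)+s\eps\,\Delta(X+G/\eps)
 +s\eps(1-s\eps)|G/\eps|^2,\notag\\
 \Delta(X+(s+iq)G)=\Delta(X+sG)+2q\nu-q^2|G|^2.\label{eq:rot}
\end{gather}
The first shows that, for $1/2\le s\le3$, on $\overline\D$,
\begin{equation}\label{eq:conc}
 \Delta(X+sG)\asymp\Delta(Z),\quad
 \Delta(X+sG)\ge(1-3\eps)\Delta(X),\quad|G|^2\ls\eps\Delta(Z).
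\end{equation}
In particular $\Delta(X)\ls\Delta(Z)$ and $|\re G\bar X|\ls\Delta(Z)$.

Let $\mathcal K$ be the set of real functions $k$ on $\T$ such that
\[
 |k|\le\eta,\qquad k\nu\ge-\eta\Delta(Z)\quad\text{a.e.}
\]
It is convex and weakly compact in $L^2$. For $k\in\mathcal K$ let
$M=M_k$ be the $H^2$ function with $\im M=k$ and $\re M(0)=0$, and put
\[
 \Omega=1+\tfrac12\tanh M,\qquad\chi=X+\Omega G .
\]
Then $|\Omega-1|\le1/2$ and $|\im\Omega|\le\eta$. On $\T$, $\im\Omega$
is $k$ times a factor in $(0,1]$, which is bounded below where
$|M|\le1$. By \eqref{eq:rot} and \eqref{eq:conc}, both $\chi$ and
$2\chi-X$ belong to $\ball$. Hence $\Delta(\chi)\ge\Delta(X)/2$ in $\D$.
Moreover, on $\T$ we have $\Delta(\chi)\ge(1-C\eta)\Delta(X)$,
$\Delta(\chi)\gtrsim\Delta(Z)$, and
\begin{equation}\label{eq:push}
 \Delta(\chi)\gtrsim k\nu\qquad\text{where }|M|\le1 .
\end{equation}

To gain compactness we put $Y(z)=X(z)+\Omega(\varrho z)G(z)$, with
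$\varrho<1$. As $\varrho\to1$, the difference $Y(z)-\chi(\varrho z)$
tends to zero uniformly in $z$ and $k$. Since $\Delta(X)$ is bounded
below and $\Delta(\chi)$ is superharmonic, we can fix $\varrho$ so that
the following hold for all $k\in\mathcal K$.
\begin{enumerate}
\item[(Y1)] On $\overline\D$: $\Delta(Y)\ge\Delta(X)/3$,
$\frac12|G|\le|Y-X|\le\frac32|G|$, and $|2Y-X|\le2-r$.
\item[(Y2)] On $\T$: $\Delta(Y)\ge(1-C\eta)\Delta(X)$ and
$\Delta(Y)\gtrsim\Delta(Z)$.
\item[(Y3)] $\Delta(Y)\asymp\Delta(Z)$ at every point where one of them
is at least $L^{-4}|G|$.
\item[(Y4)] $\int P_w(Y)\,\Delta(\chi)\Delta(Y)^{-1}dm\ls1$ for all
$w\in\D$.
\end{enumerate}
Here (Y3) follows from \eqref{eq:rot}, since $\eta$ is small. For (Y4),
divide $\T$ into arcs of length about $1-\varrho$. On each of them
$\Delta(Y)$ and $P_w(Y)$ vary by a bounded factor, by the Schwarz--Pick
lemma for $\chi$. By superharmonicity, the mean of $\Delta(\chi)$ over
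the arc is $O(\Delta(Y))$.

\subsection{Episodes}
Nothing defined in this subsection depends on $k$. For a dyadic arc $J$
of length $R=|J|$ put
\begin{align*}
 \mathcal A_J&=\{z\in\D:R\le|G|\le2R,\ |X-\zeta_J|\le20R,\
   \Delta(Z)\ge R/L\},\\
 \mathcal B_J&=\{z\in\overline\D:R/8<|G|<8R,\ |X-\zeta_J|<LR\}.
\end{align*}
Only finitely many $\mathcal A_J$ are nonempty, and for them
$R\le2\eps$. An \emph{episode} $e$ of $J$ begins at a time $T=T_e$ when
$B$ hits $\mathcal A_J$, and ends when $B$ next leaves $\mathcal B_J$.
The following episode of $J$ begins at the first visit to
$\mathcal A_J$ after that. We call $e$ \emph{final}, and write $\Fin_e$
for this event, if $B$ reaches $\T$ before leaving $\mathcal B_J$. Each
completed episode requires $B$ to travel a fixed positive distance, so
the number of episodes has exponential tails.

The sets $\mathcal B_J$ and $\mathcal B_{J'}$ are disjoint if
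$|J|\ge64|J'|$, or if $|J|=|J'|$ and $|\zeta_J-\zeta_{J'}|\ge2LR$. We
can therefore divide the arcs into $O(L)$ \emph{classes}, in each of
which the sets $\mathcal B_J$ are disjoint. The episodes of one class
follow one another in time, and at most $O(L)$ episodes are final.

With $\Phi=\Phi_{\zeta_J}$ put $x=\Phi(X)$, $x'=\Phi(Z)$ and
$\gamma=x'-x$. On $\mathcal B_J$ we have $\im x\asymp\Delta(X)$ and
$\im x'\asymp\Delta(Z)$, and $|\gamma|/|G|$ is close to $1/2$. A point
of $\mathcal B_J\cap\D$ is \emph{free} if $|\im\gamma|\ge R/L^3$. The
next lemma says that from a free point we may turn $G$ in either
direction.

\begin{lemma}\label{le:free}
Let $z_0$ be free and $\iota=\pm1$. There is $h\in H^\infty$ with
$\|h\|_\infty\ls_*1$, $h(z_0)=i$ and $\im h\ge0$, such that
$\iota\nu\ge-C_*\Delta(Z)$ a.e.\ on the subset of $\T$ where $\im h>0$.
\end{lemma}

\begin{proof}
Let $\omega$ be harmonic measure at $z_0$. For a small absolute $c$ put
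$\beta=cL^{-3}$ and $p=\pi/(2\pi-2\beta)<2/3$. The function
$u(\xi)=\max(0,\re\xi^p)$ is subharmonic in $\mathbb C$ and vanishes on
the sector $\Sigma$ of half-angle $\beta$ about the negative axis. Also
$u(\iota\gamma(z_0))\gtrsim_*R^p$. Since $x$ and $x'$ have positive
imaginary part, Smirnov's inequality gives
$\int|\gamma|^{3/4}d\omega\ls(LR)^{3/4}$. By subharmonicity and
H\"older's inequality, $\omega\{\iota\gamma\notin\Sigma\}\gtrsim_*1$.

Let $E=\{\iota\nu\ge-C_*\Delta(Z)\}\subset\T$. Off $E$ the argument of
$-i\iota G\bar X$ is within $O(1/C_*)$ of $\pi$, because
$|\re G\bar X|\ls\Delta(Z)$. Where $|X-\zeta_J|<c\beta$, the arguments
of $\gamma$ and $-iG\bar X$ differ by at most $\beta/2$. So for large
$C_*$ the set $\{\iota\gamma\notin\Sigma\}$ is contained in
$E\cup\{|X-\zeta_J|\ge c\beta\}$. The second set has $\omega$-measure
$O_*(\eps)$ by \eqref{eq:weak}. Hence $\omega(E)\gtrsim_*1$.

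Let $g$ be analytic, with $\im g=\frac\pi4 1_E$ on $\T$ and
$\re g(z_0)=0$. Take $h=\tanh g/\tan(\frac\pi4\omega(E))$.
\end{proof}

In an episode $e$, let $T'\ge T$ be the first time at which one of the
following occurs:
\[
 \text{(a) }|\im\gamma|\ge\im x/L,\quad
 \text{(b) }|\gamma-\gamma_T|\ge R/100,\quad
 \text{(c) }|x|\ge LR/8,\quad
 \text{(d) }B\in\T .
\]
If (a) occurs and $T<T'<\infty$, let $T''$ be the first later time at
which $|x-x_{T'}|+|x'-x'_{T'}|\ge R/100$ or $B\in\T$. Otherwise let
$T''=T'$. The path stays in $\mathcal B_J$ up to time $T''$. Let
$\Free_e$ be the event that $T''<\infty$ and $B_{T''}$ is free, and put
\[
 \kappa_e=1_{\Free_e}+R^{-1}\Delta(Z_\infty)1_{\{T''=\infty\}},
 \qquad a_e=\E_T\kappa_e .
\]
A dyadic arc $I'\subset J$ with $|I'|\le R/L$ is \emph{lost} in $e$ if
\begin{equation}\label{eq:lost}
 \E_T\Bigl[\frac{\Delta(w_{I'})}{|1-\bar w_{I'}X_\infty|^2};\
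 \Fin_e\Bigr]<\frac{c}{LR},
\end{equation}
where $c$ is a small absolute constant.

\begin{lemma}\label{le:lost}
$\sum\{|I'|^2:I'\text{ is lost in }e\}\ls_*R^2a_e$.
\end{lemma}

\begin{proof}
We have $\im x'_T\ge R/(4L)$. If (a) holds at time $T$, then $B_T$ is
free, $a_e=1$, and the claim is trivial. So assume that it does not.
Then $\im x_T\gtrsim R/L$, and $|\im\gamma_{T'}|\le\im x_{T'}/L$.

Fix $I'$, and put $\xi=\Phi(w_{I'})$, $u=x-\bar\xi$ and
$p=\im(-1/u)=(\im x+\im\xi)/|u|^2$. Then
$\E_Tp_{T'}=p_T\gtrsim1/(LR)$. Case (c) contributes
$O(\im u_T/(LR)^2)=O(1/(L^2R))$ to this expectation. Case (b)
contributes $O(1/(L^2R))$ too, by Lemma~\ref{le:L2} with $f=\gamma$.
Both are negligible.

Consider the term $\im\xi/|u_{T'}|^2$ in case (d), and in case (a) when
$\im x_{T'}\le\im\xi$. In the latter case, by \eqref{eq:weak}, with
probability at least $1/2$ both $x$ and $x'$ move by only $O(\im\xi)$
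afterwards. Then $e$ is final and $|u_\infty|\ls|u_{T'}|$. So the
contribution of this term is at most a constant times the left side of
\eqref{eq:lost}. Consequently every lost arc satisfies
\[
 \E_T\bigl[\im x_{T'}\,|u_{T'}|^{-2};\ \text{(a) or (d)}\bigr]
 \gtrsim1/(LR).
\]
By \eqref{eq:w11} it suffices to prove that
$\E_T[\im x_{T'};\text{(a) or (d)}]\ls_*Ra_e$.

In case (d), $\im x_{T'}\ls\Delta(Z_\infty)=R\kappa_e$. In case (a) with
$T'<\infty$,
\[
 \im x_{T'}/L=|\im\gamma_{T'}|\le\E_{T'}|\im\gamma_{T''}| .
\]
On $\Free_e$, and on $\{T''=\infty\}$, we have
$|\im\gamma_{T''}|\ls R\kappa_e$. On the remaining event
$|\im\gamma_{T''}|<R/L^3$, and by \eqref{eq:weak} this event has
conditional probability $O(\im x_{T'}/R)$. Its contribution can be
absorbed on the left. Thus $\im x_{T'}\ls LR\,\E_{T'}\kappa_e$.
\end{proof}

\subsection{The response to a given perturbation}
We now define a map $k\mapsto\bar k$ of $\mathcal K$ into itself. Let
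$\mathcal P_R$ be the set of dyadic arcs $I'$ with
\begin{equation}\label{eq:P}
 \int_{\{|1-\bar w_{I'}X|\le\lambda R\}}
 \frac{\Delta(X)}{|1-\bar w_{I'}X|^2}\,dm\ge\lambda^{-2}.
\end{equation}
It increases with $R$. For each dyadic $I'$ fix a continuous function
$0\le\alpha_{I'}\le1$ on $\overline\D$ which equals $1$ on the union of
the windows $S(I)$, and vanishes off the union of the windows $S(3I)$.
Here $I$ runs through the dyadic subarcs of $I'$ of length $2^{-K}|I'|$.

For an episode $e$, let $\alpha_e$ be the maximum of $\alpha_{I'}$ over
the arcs $I'\in\mathcal P_R$ that are lost in $e$ (zero if there are
none). Put
\[
 k_e^+=\lambda^2R^{-2}\,\nu_\infty\,\Delta(Y_\infty)\,
 \alpha_e(Y_\infty)\,1_{\Fin_e},\qquad d_e=\E_T|k_e^+| .
\]
Then $|k_e^+|\ls_*\Delta(Y_\infty)\alpha_e(Y_\infty)/R\ls_*2^{-K}$.
By (Y3), $R/L\ls\Delta(Y_T)\ls R$. Hence \eqref{eq:carl} and
Lemma~\ref{le:lost} give
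\[
 d_e\ls_*2^{-K}R^{-2}\sum_{I'\text{ lost}}|I'|^2\ls_*2^{-K}a_e .
\]
Let $c_e=\E_Tk_e^+/a_e$, with $c_e=0$ if $a_e=0$. Then
$|c_e|\ls_*2^{-K}$ and $|c_e|a_e\le d_e$.

The variable $k_e=k_e^+-c_e\kappa_e$ satisfies $\E_Tk_e=0$. Let $W_e$ be
the holomorphic martingale which vanishes up to time $T$, is constant
after the end of $e$, and has $\im W_{e,\infty}=k_e$. On $\Free_e$ let
$h_e$ be given by Lemma~\ref{le:free} with $z_0=B_{T''}$ and $\iota$ the
sign of $-c_e$. Put $N_{e,t}=-c_e(h_e(B_t)-i)$ on $\Free_e$ for
$t\ge T''$, and $N_{e,t}=0$ otherwise. Then
\[
 \im(W_e+N_e)_\infty=k_e^+-c_eR^{-1}\Delta(Z_\infty)1_{\{T''=\infty\}}
 -c_e1_{\Free_e}\im h_e(B_\infty).
\]
Finally, define
\[
 \vartheta_e=\Bigl(1-\eta^{-2}\sum_{e'}|c_{e'}|1_{\Free_{e'}}\Bigr)_+,
 \qquad\mathbf M=\sum_e\vartheta_e(W_e+N_e),
\]
where $e'$ runs through the earlier episodes of the class of $e$, and
let
\[
 \bar k=\E[\im\mathbf M_\infty\mid B_\infty].
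\]
The factor $\vartheta_e$ is known at time $T_e$, so $\mathbf M$ is a
square integrable holomorphic martingale. Hence
$M_{\bar k}=\E[\mathbf M_\infty\mid B_\infty]$.

The cut-off ensures that
$\sum_e\vartheta_e|c_e|1_{\Free_e}\ls_*\eta^2+2^{-K}$. Since only $O(L)$
episodes are final, we obtain $|\im\mathbf M_\infty|\le\eta$ and
\begin{equation}\label{eq:sign}
 \nu_\infty\im\mathbf M_\infty\ge
 \sum_e\vartheta_ek_e^+\nu_\infty-\eta\Delta(Z_\infty).
\end{equation}
Every term of the sum is nonnegative, so $\bar k\in\mathcal K$.

If $k_n\to k$ weakly, the corresponding maps $Y$ converge uniformly. As
$\Delta(Y)$ is uniformly bounded below, only finitely many
$\alpha_{I'}$ play a role. Thus $k_e^+$, $c_e$ and $\vartheta_e$
converge, and $\bar k_n\to\bar k$ in $L^2$ by bounded convergence. The
Schauder--Tychonoff theorem provides $k\in\mathcal K$ with $\bar k=k$.
We fix this $k$ from now on.

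\begin{lemma}\label{le:small}
For every $w\in\D$,
\begin{gather*}
 \int|M_k|\,P_w(Y)\,dm\ls_*2^{-K/2},\\
 \E\bigl[P_w(Y_\infty);\ \vartheta_e<\tfrac12\text{ for some }e\bigr]
 \ls_*\eta^{-2}2^{-K}.
\end{gather*}
\end{lemma}

\begin{proof}
Write $F=F_w(Y)$, $P=\re F$ and $V=1-\bar wY$. We first show that
\begin{equation}\label{eq:D}
 D:=\E\sum_ed_eP_{T_e}=\E\sum_e|k_e^+|P_{T_e}\ls_*2^{-K}.
\end{equation}
On $\Fin_e$ we have $|Y_\infty-Y_T|\ls_*R\ls_*\Delta(Y_T)$, so
$P_T\ls_*(\Delta(w)+R)/(R+|V_\infty|)^2$. Since
$\sum_e|k_e^+|\ls_*2^{-K}$, the terms with $\Delta(w)$ contribute
$O_*(2^{-K}\E P_\infty)=O_*(2^{-K})$.

Let $R(I')$ be the least dyadic $R\ge|I'|$ with $I'\in\mathcal P_R$, and
put $\ell(I')=R(I')+|1-\bar ww_{I'}|$. By \eqref{eq:carl},
$\E[\Delta(Y_\infty)\alpha_{I'}(Y_\infty)]\ls2^{-K}|I'|^2$. So the other
terms contribute at most $C_*2^{-K}\sum|I'|^2/\ell(I')^2$. Let $\mu$ be
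the image of $\Delta(X)\,dm$ under $X$. If $\ell(I')\approx2^{-j}$, the
integral in \eqref{eq:P} with $R=R(I')$ involves only the part of $\mu$
in $\{a:|1-\bar wa|\ls\lambda2^{-j}\}$. By \eqref{eq:w11},
\[
 \sum_{I'}\frac{|I'|^2}{\ell(I')^2}
 \ls_*\sum_j4^j\mu\{|1-\bar wa|\ls\lambda2^{-j}\}
 \ls_*\int\frac{d\mu(a)}{|1-\bar wa|^2}\le P_w(X(0))\ls1 .
\]
This proves \eqref{eq:D}.

Next fix $e$ and write $W=W_{e,\infty}$. We have $\overline W=W-2ik_e$,
while $W^2$, $WF_\infty$ and $W^2F_\infty$ have zero mean given the past
at $T$. This leads to the identities
\begin{align*}
 \E_T[WP_\infty]&=i\,\E_T\bigl[k_e(\bar F_\infty-\bar F_T)\bigr],\\
 \E_T[|W|^2P_\infty]&=2\E_T\bigl[k_e\im\bigl(W(F_\infty-F_T)\bigr)\bigr]
 +2P_T\E_Tk_e^2 .
\end{align*}
Split $k_e=k'+k''$ with $k''=-c_e1_{\Free_e}$. Then
$\E_T(|k'|+|k''|)\le2d_e$ and $\E_Tk_e^2\ls d_e$. The variable $k'$
lives on $\Fin_e$, and $|k'|\ls_*\Delta(Y_\infty)/R$ by (Y2). Therefore
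\[
 |k'|\,|F_\infty-F_T|\ls_*\frac{|k'|R}{|V_\infty||V_T|}
 \ls_*(|k'|P_TP_\infty)^{1/2}.
\]
In the terms with $k''$ we may replace the time $\infty$ by $T''$. On
$\Free_e$ we have $\Delta(Y_{T''})\gtrsim_*R$ by (Y3), and hence
$|F_{T''}-F_T|+P_{T''}\ls_*P_T$. Also
$\E_T|W_{e,T''}|^2\le2\E_Tk_e^2$. The Cauchy--Schwarz inequality now
gives
\begin{gather*}
 |\E_T[WP_\infty]|\ls_*
 \bigl(d_eP_T\,\E_T[P_\infty;\Fin_e]\bigr)^{1/2}+d_eP_T,\\
 \E_T[|W|^2P_\infty]\ls_*d_eP_T,\qquad
 \E_T[|c_e|1_{\Free_e}P_\infty]\ls_*d_eP_T .
\end{gather*}

Let $\mathbb Q=P_\infty\cdot\Prob$, a measure of mass $O(1)$. The
$\mathbb Q$-conditional mean of $W$ at time $T$ is
$\E_T[WP_\infty]/P_T$. Within one class, the variables
$\vartheta_eW_{e,\infty}$ minus their conditional means are
$\mathbb Q$-martingale differences. Their sum has second moment
$O_*(D)$. The conditional means have total $L^1(\mathbb Q)$ norm
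$O_*(D^{1/2}+D)$, because at most one episode of the class is final.
Finally, $\sum_e|c_e|1_{\Free_e}$, and with it $\sum_e|N_{e,\infty}|$,
has $\mathbb Q$-integral $O_*(D)$. Thus
$\E[|\mathbf M_\infty|P_\infty]\ls_*2^{-K/2}$. Conditioning on
$B_\infty$ gives the first assertion, and Markov's inequality gives the
second.
\end{proof}

\subsection{The fixed point does not concentrate mass}

\begin{lemma}\label{le:mass}
$m\{Y\in S(I),\ |G|\ge4^K|I|\}\ls\lambda^{-2}|I|$ for all dyadic $I$.
\end{lemma}

\begin{proof}
Let $\mathcal E=\{Y_\infty\in S(I),\ |G_\infty|\ge4^K|I|\}$. We may
assume $4^K|I|\le2\eps$. Let $I'\supset I$ be dyadic with
$|I'|=2^K|I|$, and put $w=w_I$, $w'=w_{I'}$. Call an event \emph{small}
if its intersection with $\mathcal E$ has probability
$O(\lambda^{-2}|I|)$. We cover $\mathcal E$ by boundedly many small
events.

\smallskip\noindent\emph{Step 1: most paths end in a suitable episode.}
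With $\Phi=\Phi_{\zeta_I}$ put $x=\Phi(X)$, $y=\Phi(Y)$,
$v=y-\overline{\Phi(w)}$, $f=-1/v$ and $p=\im f$. Then $p_0\ls1$, and
$p\gtrsim1/|I|$ where $Y\in S(I)$. So an event $A$ determined at a
stopping time $\tau$ is small if $\E[p_\tau;A]\ls\lambda^{-2}$.

Let $\sigma$ be the first time that $|G|\ge\lambda|1-\bar w'Y|$. On
$\mathcal E$ we have $0<\sigma<\infty$, and
$|v_\sigma|\ls|G_\sigma|/\lambda$. Let $\tau$ be the first later time
that $|x-x_\sigma|+|y-y_\sigma|\ge|G_\sigma|/1000$. By (Y1),
$\im x_\tau\ls\im v_\tau$. Lemma~\ref{le:L2}, applied to $x$ and to $y$,
gives
\[
 \E_\sigma[p_\tau;\tau<\infty]\ls\im v_\sigma/|G_\sigma|^2
 \ls\lambda^{-2}p_\sigma .
\]
So we may discard $\{\tau<\infty\}$. On the remaining paths, (Y1) shows
that $|G|$ varies by a factor less than $4$ after time $\sigma$. Thus
what remains of $\mathcal E$ lies in
\[
 \mathcal T=\{\sigma<\infty,\ |G_\sigma|\ge4^{K-1}|I|\}.
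\]
On $\mathcal T$ we have
$\rho:=|v_\sigma|\asymp|G_\sigma|/\lambda$ and
$p_\sigma\ls P_{w'}(Y_\sigma)$.

Let $\sigma'\ge\sigma$ be the first time that $p\ge1/\rho$. It is finite
on $\mathcal E\cap\mathcal T$. With $\xi=\re(f-f_\sigma)$, the process
$3\xi^2p-p^3=\im(f-\re f_\sigma)^3$ is a martingale, whence
$3\E_\sigma[\xi_{\sigma'}^2p_{\sigma'}]\le p_\sigma/\rho^2$. So we may
also discard $\mathcal T\cap\{|\xi_{\sigma'}|>\lambda/\rho\}$. Then
$\im v_{\sigma'}=p_{\sigma'}/|f_{\sigma'}|^2\gtrsim\rho/\lambda^2$. By
(Y3) it follows that
$\Delta(Z_{\sigma'})\gtrsim|G_{\sigma'}|/\lambda^3$.

Let $J\supset I$ be the dyadic arc whose length satisfies
$R\le|G_{\sigma'}|<2R$. Then $B_{\sigma'}\in\mathcal A_J$, and the path
stays in $\mathcal B_J$ afterwards. Thus $J$ has a final episode $e$,
with $I'\subset J$, $|I'|\le R/L$ and $|G_\sigma|\le8R$. There are three
cases.

\smallskip\noindent\emph{Step 2: $I'$ is not lost in $e$.}
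By \eqref{eq:carl}, $\Prob_{T_e}(Y_\infty\in S(I))\ls L|I|/R$. By the
negation of \eqref{eq:lost}, the paths in this case have probability at
most
\[
 C_*|I|\;\E\sum_e\frac{\Delta(w')}{|1-\bar w'X_\infty|^2}\,1_{\Fin_e},
\]
the sum being over episodes of arcs containing $I'$. On these events
$|G_\infty|>L^{-2}|1-\bar w'X_\infty|$, and their overlap is $O(L)$. By
\eqref{eq:H2} the probability is $O_*(\eps|I|)$, so this case is small.

\smallskip\noindent\emph{Step 3: $I'\notin\mathcal P_R$.}
Let $R_0\le1$ be the largest dyadic length with
$I'\notin\mathcal P_{R_0}$. The paths in question lie in
$\mathcal Y=\mathcal T\cap\{|G_\sigma|\le8R_0\}$, and we may assume that
$R_0\ge|I'|$. Writing $P=P_{w'}$, it suffices to show that
$\E[P(Y_\sigma);\mathcal Y]\ls\lambda^{-2}$.

Let $\sigma_0$ be the first time that $|1-\bar w'Y|\le R_0$. On
$\mathcal Y$ we have $\sigma_0\le\sigma<\infty$. When
$\sigma_0<\infty$, we have $|1-\bar w'Y_{\sigma_0}|\asymp R_0$, so
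$P(Y_{\sigma_0})\ls1/R_0$. As in \eqref{eq:carl},
$\Prob(\sigma_0<\infty)\ls R_0$. If also $\sigma_0\le\sigma$, then
$|G_{\sigma_0}|\le\lambda R_0$, so $X_{\sigma_0}$ lies in a fixed window
of size $O(\lambda R_0)$. By \eqref{eq:H}, the paths with
$|G_{\sigma_0}|>\lambda^{-2}R_0$ therefore contribute only
$O(\eps\lambda)$. It remains to consider
\[
 \mathcal U=\{\sigma_0\le\sigma,\ \sigma_0<\infty,\
 |G_{\sigma_0}|\le\lambda^{-2}R_0\}.
\]
On $\mathcal U$ we have
$|P(Y_{\sigma_0})-P(X_{\sigma_0})|\ls\lambda^{-2}/R_0$. Optional
stopping gives
\[
 \E[P(Y_\sigma)-P(X_\sigma);\ \mathcal U]\ls\lambda^{-2}.
\]
If $\sigma<\infty$, then $P(X_\sigma)\le P(Y_\sigma)/2$ by (Y1). If
$\sigma=\infty$ and $|G_\infty|\le\lambda^{-2}|1-\bar w'X_\infty|$, then
$P(Y_\infty)\ge(1-C\lambda^{-2})P(X_\infty)$ by (Y2). Hence
\[
 \E[P(Y_\sigma);\mathcal U,\ \sigma<\infty]\ls\lambda^{-2}+
 \E\bigl[P(X_\infty);\ \mathcal U,\
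 |G_\infty|>\lambda^{-2}|1-\bar w'X_\infty|\bigr].
\]
In the last expectation, the term of $P$ with numerator $\Delta(w')$
contributes $O(\eps)$ by \eqref{eq:H2}. The term with numerator
$\Delta(X_\infty)$ contributes less than $\lambda^{-2}$ on
$\{|1-\bar w'X_\infty|\le\lambda R_0\}$, since
$I'\notin\mathcal P_{R_0}$. On the complement it contributes at most
\[
 (\lambda R_0)^{-2}\,\E[\Delta(X_{\sigma_0});\mathcal U]\ls\lambda^{-2},
\]
because $\Delta(X)$ is a supermartingale. So this case is small.

\smallskip\noindent\emph{Step 4: $I'$ is lost in $e$ and belongs to
$\mathcal P_R$.}
Now $\alpha_e(Y_\infty)=1$. By Lemma~\ref{le:small} we may discard the
paths on which $\vartheta_e<1/2$. Let $\pi(\zeta)$ be the probability,
given $B_\infty=\zeta$, that some final episode has
$\alpha_e(Y_\infty)=1$ and $\vartheta_e\ge1/2$. For such an episode
$|\re G\bar X|\ls\Delta(Y)\ls2^{-K}R$ at $\zeta$, so $|\nu|\gtrsim R$
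and $k_e^+\nu\gtrsim\lambda^2\Delta(Y)$. Since $k=\bar k$, inequality
\eqref{eq:sign} gives
\[
 k\nu\ge c\lambda^2\pi\,\Delta(Y)-\eta\Delta(Z)\qquad\text{on }\T .
\]
By \eqref{eq:push} and (Y2),
$\lambda^2\pi\ls1+\Delta(\chi)/\Delta(Y)$ where $|M_k|\le1$. Hence, by
(Y4) and Lemma~\ref{le:small},
\[
 \frac1{|I|}\int_{\{Y\in S(I)\}}\pi\,dm\ls\int\pi P_w(Y)\,dm
 \ls\lambda^{-2}+\int|M_k|P_w(Y)\,dm\ls\lambda^{-2}.
\]
This case is small too, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bend}]
Let $I$ be any arc. We split the integral defining $\mm(Y,X)$ according
to the size of $G$. The part where $|G|\ge2\cdot4^K|I|$ is
$O(\lambda^{-2}|I|)$, by Lemma~\ref{le:mass} applied to two dyadic arcs
covering $I$. Where $\sqrt\eps\,|I|<|G|<2\cdot4^K|I|$, the point $X$
lies in a window of size $O(4^K|I|)$, so this part is $O(\eps4^K|I|)$ by
\eqref{eq:H}. The rest is $O(\eps|I|)$ by \eqref{eq:carl}. In the same
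way, \eqref{eq:H} and \eqref{eq:carl} give $\mm(X,Y)\ls\eps$. By
Proposition~\ref{pr:dist},
\[
 \|C_Y-C_X\|\ls\lambda^{-1/2}.
\]

Let $r\to1$ along a sequence for which the functions
$\Omega(\varrho\,\cdot)$ converge locally uniformly. Then $X\to\varphi$,
and $Y$ tends to a function $\chi$ of the required form. By (Y1),
$2\chi-\varphi\in\ball$. The norm of a difference of composition
operators is lower semicontinuous under locally uniform convergence of
the symbols. So $\|C_\chi-C_\varphi\|\ls\lambda^{-1/2}$, which is less
than $\delta$ for large $\lambda$.
\end{proof}

If $\psi\ne\varphi$, then $\chi\ne\varphi$. This completes the proof of
Main Theorem.

\begin{proof}[Proof of Corollary~\ref{cor:ess}]
Suppose that $\psi\ne\varphi$ and $\|C_\varphi-C_\psi\|_e$ is
sufficiently small. By Proposition~\ref{pr:dist}, the function
$b=|\psi-\varphi|$ satisfies \eqref{eq:negl} for all arcs shorter than
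some $t\in(0,1)$. Then $tb/2$ is $\eps$-negligible. So an operator that
is not essentially isolated satisfies (iii), and is not isolated.

The map $\chi$ of Theorem~\ref{th:bend} is the midpoint of $\varphi$ and
$2\chi-\varphi$, so it is not extreme. Thus every non-isolated operator
is a limit of operators with non-extreme symbols. Conversely, the latter
satisfy (ii) with $b=0$, and the non-isolated points form a closed set.
\end{proof}

\section{The component of the compact operators}\label{sec:comp}

Recall that the Aleksandrov--Clark measure $\tau_{\varphi,\alpha}$,
$\alpha\in\T$, is the measure whose Poisson integral is
$(1-|\varphi|^2)/|\alpha-\varphi|^2$. It depends weak* continuously on
$\alpha$ and on $\varphi$ (under locally uniform convergence). The map
$\varphi$ has no finite angular derivative if and only if none of these
measures has an atom \cite{CMR}. If $|\varphi|<1$ a.e., then
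\begin{equation}\label{eq:AC}
 m\{\zeta\in E:\varphi(\zeta)\in S(I)\}\ls|I|\int_EP_{w_I}(\varphi)\,dm
 \le|I|\sup_\alpha\tau_{\varphi,\alpha}(E).
\end{equation}

Let $0<W\le1$ be measurable on a closed arc $\Gamma\ne\T$ with endpoints
$a,a'$. Assume that $|\zeta-a|^{-1/2}|\zeta-a'|^{-1/2}\log W$ is
integrable on $\Gamma$. Then we can solve the Dirichlet problem in
$\widehat{\mathbb C}\setminus\Gamma$ with data $\log W$ on both sides of
$\Gamma$. The solution $U$ is symmetric with respect to $\T$, so it has
a conjugate $\tilde U$ vanishing on $\T\setminus\Gamma$. The function
$G_\Gamma=\exp(U+i\tilde U)$ satisfies
\begin{equation}\label{eq:slit}
 G_\Gamma\in\ball,\qquad|G_\Gamma|=W\text{ a.e.\ on }\Gamma,\qquad
 G_\Gamma>0\text{ on }\T\setminus\Gamma .
\end{equation}
If $\log W$ is integrable, almost every choice of endpoints is
admissible, by Fubini's theorem.

\begin{proof}[Proof of Corollary~\ref{cor:comp}]
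Necessity follows from MacCluer's theorem and Main Theorem. For
sufficiency, consider the maps $\chi$ given by Theorem~\ref{th:bend}.
They are not extreme and satisfy $1-|\chi|\ge(1-|\varphi|)/2$ in $\D$.
By the Julia--Carath\'eodory theorem they have no finite angular
derivative. Since components are closed, we may therefore assume that
$\varphi$ is not extreme. We join it to a compact symbol by removing the
singular mass at a moving point, an idea taken from \cite{GGNS}.

Take $W=1-|\varphi|$. After a rotation, $1$ is an admissible endpoint.
For almost every $s$ let $G_s$ be the function \eqref{eq:slit} for the
arc $\{e^{i\theta}:s\le\theta\le2\pi\}$, and put
\[
 H_t=\frac1{4\pi}\int_0^tG_s\,ds,\qquad
 \varphi_t=\varphi\,(1-H_t),\qquad0\le t\le2\pi .
\]
At $e^{i\theta}$ the part of $H_t$ with $s>\theta$ is a number
$A_t\in[0,1/2]$, and the rest has modulus at most $W/2$. Hence
$\varphi(1-2H_t)\in\ball$. So $1-|\varphi_t|\ge(1-|\varphi|)/2$ in $\D$,
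and no $\varphi_t$ has a finite angular derivative. The measures
$\tau_{\varphi_t,\alpha}$ thus form a weak* compact family without
atoms, and short arcs have uniformly small mass.

On $\T$ we have $1-|\varphi_t|\ge W/2+|\varphi|A_t$, which is bounded
below on compact subarcs of $\{0<\theta<t\}$. Also
$|\varphi_t-\varphi_{t'}|\le|t-t'|$ everywhere, and
$|\varphi_t-\varphi_{t'}|\le|t-t'|W$ where $\theta\ge\max(t,t')$. Let
$E$ consist of two short arcs centred at $1$ and $e^{it}$. Off $E$, the
ratio of $|\varphi_t-\varphi_{t'}|$ to either $1-|\varphi_t|$ or
$1-|\varphi_{t'}|$ tends uniformly to zero as $t'\to t$. On $E$ we use
\eqref{eq:AC}. By Proposition~\ref{pr:dist}, $t\mapsto C_{\varphi_t}$ is
continuous.

Finally, $|\varphi_{2\pi}|$ is bounded away from $1$ outside any
neighbourhood of the point $1$. By \eqref{eq:AC} its pull-back measure
is a vanishing Carleson measure, so $C_{\varphi_{2\pi}}$ is compact
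\cite{CMc}.
\end{proof}

\section{Further remarks and open problems}\label{sec:further}

Main Theorem yields explicit tests in both directions. The first one
below rests on the logarithmic integral argument of \cite{ShSu}, and
needs no regularity of the symbol.

\begin{proposition}\label{pr:tests}
\textup{(a)} Suppose that for some $\eps>0$ the dyadic arcs with
$m\{\varphi\in S(I)\}\ge\eps|I|$ have infinite total length. Then
$C_\varphi$ is isolated.

\textup{(b)} Suppose that the singular parts of all the measures
$\tau_{\varphi,\alpha}$ are carried by a closed set $F$, and that
$\log(1-|\varphi|)$ is integrable on a neighbourhood of $F$. Then
$C_\varphi$ is not isolated.
\end{proposition}

\begin{proof}
(a) If $\psi\ne\varphi$ and $b=|\psi-\varphi|$ is $\eps/2$-negligible,
the arcs in question satisfy
\[
 \frac\eps2\sum|I|\le\sum m\{\varphi\in S(I),\ b\le|I|\}
 \ls\int\log\frac4b\,dm<\infty .
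\]

(b) We may assume that $\varphi$ is extreme. Cover $F$ by the interiors
of finitely many admissible arcs $\Gamma_j$ for $W=1-|\varphi|$, and put
$\psi=\varphi(1-\prod G_{\Gamma_j})\in\ball$. Then $\psi\ne\varphi$, and
$|\psi-\varphi|\le1-|\varphi|$ off $E=\T\setminus\bigcup\Gamma_j$.

Suppose that arcs $I_n$ shrink to $\alpha$. Then
$P_{w_{I_n}}(\varphi)\,dm\to\tau_{\varphi,\alpha}$ weak*. By Fatou's
lemma, the parts of these measures outside $\{\varphi\in S(I_n)\}$
already account for the absolutely continuous part of the limit. Since
$\overline E\cap F=\emptyset$, it follows that
$m\{\zeta\in E:\varphi\in S(I)\}=o(|I|)$ as $|I|\to0$. Hence
$t|\psi-\varphi|$ is $\eps$-negligible for small $t$, and (iii) holds.
\end{proof}

\begin{example}
There is a non-compact operator in $\Comp_K(H^2)$ whose symbol is an
extreme point.
\end{example}

Let $\mu\ne0$ be a continuous singular measure on the right half of
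$\T$. Put $u(-e^{is})=e^{-1/s}$ for $0<s<1$, and $u=1$ elsewhere. Define
$\varphi$ by $\tau_{\varphi,1}=\mu+u\,dm$ and $\im\varphi(0)=0$. Then
$1-|\varphi|^2=u|1-\varphi|^2$ on $\T$, so $\varphi$ is extreme. Away
from the point $-1$, the values of $\varphi$ can approach $\T$ only at
$1$. At $-1$ the jump of $u$ forces $\varphi$ to have radial limit $1$.
So $\mu$ is the only singular part of any $\tau_{\varphi,\alpha}$.
Proposition~\ref{pr:tests}(b) and Corollary~\ref{cor:comp} apply, and
$C_\varphi$ is non-compact because $\mu\ne0$ (see \cite[Sec.~2]{GGNS}).

\smallskip
Condition (ii) is exact, but it is not a closed formula, since it asks
for the existence of a suitable $b$. The two tests above do not cover
every symbol. In addition, our proof of Corollary~\ref{cor:comp} reaches
extreme symbols by a limit and not by a path. We leave the following
questions open.

\begin{problem}
Can the function $b$ in condition \textup{(ii)} be chosen canonically in
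terms of $\varphi$ and $\eps$? Is $\Comp_K(H^2)$ arcwise connected?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Be} E. Berkson, \emph{Composition operators isolated in the
uniform operator topology}, Proc. Amer. Math. Soc. \textbf{81} (1981),
230--232.

\bibitem{CCKP} B. R. Choe, K. Choi, H. Koo and I. Park, \emph{Compact
difference of composition operators on the Hardy spaces}, Trans. Amer.
Math. Soc. Ser. B \textbf{9} (2022), 733--756.

\bibitem{CCKY} B. R. Choe, K. Choi, H. Koo and J. Yang, \emph{Difference
of weighted composition operators}, J. Funct. Anal. \textbf{278} (2020),
108401.

\bibitem{CMR} J. A. Cima, A. L. Matheson and W. T. Ross, \emph{The
Cauchy Transform}, Amer. Math. Soc., 2006.

\bibitem{CMc} C. C. Cowen and B. D. MacCluer, \emph{Composition
Operators on Spaces of Analytic Functions}, CRC Press, 1995.

\bibitem{GGNS} E. A. Gallardo-Guti\'errez, M. J. Gonz\'alez, P. J.
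Nieminen and E. Saksman, \emph{On the connected component of compact
composition operators on the Hardy space}, Adv. Math. \textbf{219}
(2008), 986--1001.

\bibitem{LiSh} S. Li and Y. Shi, \emph{Joint Nevanlinna counting and
essential norms for differences of composition operators on Hardy
spaces}, arXiv:2612.11513.

\bibitem{Mc} B. D. MacCluer, \emph{Components in the space of
composition operators}, Integral Equations Operator Theory \textbf{12}
(1989), 725--738.

\bibitem{Mu} P. F. X. M\"uller, \emph{Hardy Martingales}, Cambridge
Univ. Press, 2022.

\bibitem{ShSu} J. H. Shapiro and C. Sundberg, \emph{Isolation amongst
the composition operators}, Pacific J. Math. \textbf{145} (1990),
117--152.

\bibitem{Va} N. Th. Varopoulos, \emph{The Helson--Szeg\H{o} theorem and
$A_p$-functions for Brownian motion and several variables}, J. Funct.
Anal. \textbf{39} (1980), 85--121.

\end{thebibliography}

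\end{document}
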